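\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\begin{center}
\large\bf On the minimax estimation of the Steiner polynomial\\ of sets fulfilling rolling-type conditions
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
If a ball rolls inside and outside a compact set $S\subset\R^d$, the volume of its small parallel sets is a polynomial whose coefficients are Federer's total curvatures $\Phi_i(S)$. We determine how accurately they can be estimated from $n$ random points in $S$.
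First, for $1\le j\le d-1$, the curvature $\Phi_{d-j}(S)$ is approximated by a polynomial of degree $j+1$ in the indicator of $S$.
Second, this polynomial is combined with the $\alpha$-convex hull of the sample to obtain an estimator with rate $n^{-\rho_j}$, where $\rho_j=\frac{2}{d+1}\bigl(1+\frac{d-1}{j(d+2)+4}\bigr)$. The sampling density may be unknown.
Third, this rate is shown to be optimal, even for uniform samples from smooth convex bodies. Thus each coefficient has its own minimax exponent.
Fourth, over the class of all convex bodies in a ball, the mean width is proved to be the only non-constant intrinsic volume for which the convex hull gives a rate-optimal estimator. This answers a question in Brunel (2018).
\end{abstract}

\section{Introduction}

Much of the geometry of a compact set $S\subset\R^d$, $d\ge2$, is summarized by the Lebesgue measure $\mu(B(S,t))$ of its parallel sets. Federer \cite{federer} proved that, for $0\le t<\mathrm{reach}(S)$,
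\begin{equation}\label{steiner}
\mu(B(S,t))=\sum_{j=0}^d b_j\,t^j\,\Phi_{d-j}(S),
\end{equation}
where $b_j$ is the volume of the unit ball of $\R^j$. The numbers $\Phi_i(S)$ are known as \emph{total curvatures}, \emph{intrinsic volumes} or \emph{Minkowski functionals}. Up to constants, $j=0,1,2$ give the volume, the boundary measure and the integrated mean curvature. For convex sets $j=d-1$ gives the mean width, and $\Phi_0$ is the Euler characteristic $\chi$. This paper asks how well these coefficients can be recovered from a random sample $X_1,\ldots,X_n$ drawn on $S$.

For the volume the answer is known. Under uniform sampling the minimax rate is $n^{-(d+3)/(2d+2)}$, both for convex sets (Gayraud \cite{gayraud}, Baldin and Rei\ss\ \cite{baldin}) and under a two-sided rolling condition (Arias-Castro et al.\ \cite{apr}).

Cuevas et al.\ \cite{cfp} used the continuity of Federer's curvatures to prove that, in the plane, the boundary length of the $r$-convex hull of the sample is consistent. Rates of order $n^{-2/(d+1)}$, up to logarithms, were later obtained for plug-in estimators of the boundary measure by Arias-Castro and Rodr\'iguez-Casal \cite{ar} when $d=2$, and by Aaron et al.\ \cite{acf} in general. The latter authors conjectured that the minimax rate is the same as for the volume.

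Less is known for $j\ge2$. Cuevas and Pateiro-L\'opez \cite{cp} estimate the whole polynomial (\ref{steiner}), and Cholaquidis et al.\ \cite{ccm} obtain the rate $(\log n/n)^{1/d}$ for its coefficients under mild assumptions; see also Hug et al.\ \cite{hks}. For a convex body with a rolling ball, the intrinsic volumes of the convex hull of the sample have errors of order $n^{-2/(d+1)}$ (B\"or\"oczky et al.\ \cite{bhh}). Brunel \cite[Section 2.3]{brunel} points out that, except for the volume, it is not known whether these plug-in estimators are optimal.

\medskip
Our main result is that, under the two-sided rolling condition, the minimax risk for $\Phi_{d-j}(S)$, $1\le j\le d-1$, is of exact order
\begin{equation}\label{rate}
n^{-\rho_j},\qquad \rho_j=\frac{2}{d+1}\left(1+\frac{d-1}{j(d+2)+4}\right).
\end{equation}
Putting $j=0$ in (\ref{rate}) gives the known rate for the volume. The exponents decrease strictly with $j$, so the conjecture in \cite{acf} fails on this class, and all of them exceed the plug-in exponent $2/(d+1)$. In $\R^3$ they are $3/4$ for the volume, $11/18$ for the surface area and $4/7$ for the integrated mean curvature.

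\medskip
We use the following notation. The Euclidean norm is $\|\cdot\|$, closed and open balls are $B(x,r)$ and $\mathring B(x,r)$, and $d_H$ is the Hausdorff distance. The letters $c,C$ denote positive constants, which may change from line to line and depend only on $d$ and on the parameters of the model. Throughout, $n$ is large enough in terms of these parameters.

For a Poisson process $\eta$ with finite diffuse intensity measure $\Lambda$ we need three standard facts (Last and Penrose \cite[Ths.\ 4.4, 18.7, 20.4]{lp}). \emph{Mecke's formula} says that the mean of $\sum u(x_1,\ldots,x_k,\eta)$, summed over tuples of distinct points of $\eta$, is $\int\E u(x_1,\ldots,x_k,\eta\cup\{x_1,\ldots,x_k\})\,d\Lambda^k$. \emph{Poincar\'e's inequality} is $\Var W(\eta)\le\int\E[W(\eta\cup\{z\})-W(\eta)]^2\Lambda(dz)$. \emph{Harris' inequality} says that an increasing and a decreasing functional of $\eta$ have non-positive covariance.

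\medskip
The paper is organized as follows. Section \ref{sec:roll} describes the model. In Section \ref{sec:poly} we approximate $\Phi_{d-j}$ by a functional which looks at only $j+1$ points at a time (Proposition \ref{bias}). The estimator and the upper bound in (\ref{rate}) are given in Section \ref{sec:upper} (Theorem \ref{upper}). The lower bound is proved in Section \ref{sec:lower} (Theorem \ref{lower}), using two random convex bodies which no $j$ points can tell apart. In subsection \ref{sub:vol} we obtain the minimax rate for the parallel volume, and in subsection \ref{sub:conv} we settle Brunel's question without smoothness assumptions (Theorem \ref{convex}).

\section{Rolling-type assumptions and total curvatures}\label{sec:roll}

We work with the rolling condition of Walther \cite{walther}, imposed on both sides of the boundary.

\begin{definition}
Given $0<r<R$, let $\mathcal S$ be the class of non-empty compact sets $S\subset B(0,R)$ such that for each $p\in\partial S$ there is a unit vector $\nu(p)$ with $B(p-r\nu(p),r)\subset S$ and $\mathring B(p+r\nu(p),r)\cap S=\emptyset$.
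\end{definition}

\begin{definition}
Given $Q>1$, let $\mathcal P$ be the class of pairs $(S,f)$, where $S\in\mathcal S$ and $f\ge1/Q$ is a probability density on $S$ which extends to a $C^4$ function on $\R^d$ whose derivatives of orders $0$ to $4$ are bounded by $Q$. We take $Q$ so large that the uniform densities are included.
\end{definition}

Sets in $\mathcal S$ have reach at least $r$, so the following result applies to them.

\begin{theorem}\label{fed} (Federer (1959, Ths.\ 4.13, 5.9, 5.19, 6.13))
The non-empty compact subsets of $B(0,R)$ with reach at least $r$ form a $d_H$-compact class. On this class each $\Phi_i$ is continuous, $\Phi_0=\chi$, and
\[
\int\chi(S\cap E)\,dE=c_{d,j}\,\Phi_{d-j}(S).
\]
Here $c_{d,j}>0$, and the integral is over the flats $E=V+y$, with $V$ a uniformly distributed $j$-dimensional subspace and Lebesgue measure for $y\in V^\perp$.
\end{theorem}

Let $\delta(x)=\mathrm{dist}(x,S^c)-\mathrm{dist}(x,S)$ be the signed \emph{depth} of $x$. It is $1$-Lipschitz. If $|\delta(x)|<r$, then $x=p-\delta(x)\nu(p)$, where $p$ is the nearest boundary point, and we put $\nu(x)=\nu(p)$.

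\begin{lemma}\label{geom}
Let $S\in\mathcal S$. If $|\delta(x)|\le r/2$ and $y\in\R^d$, then
\begin{equation}\label{taylor}
|\delta(y)-\delta(x)+\langle\nu(x),y-x\rangle|\le\|y-x\|^2/r .
\end{equation}
The map $\nu$ is $C$-Lipschitz on $\{|\delta|\le r/2\}$. For every ball $B(x,u)$ and interval $J\subset[-r/4,r/4]$,
\begin{equation}\label{slab}
\mu\{y\in B(x,u):\delta(y)\in J\}\le Cu^{d-1}|J|.
\end{equation}
\end{lemma}

\begin{proof}
With $o_\pm=p\pm r\nu(p)$ we have $r-\|y-o_-\|\le\delta(y)\le\|y-o_+\|-r$, with equalities at $y=x$. Now (\ref{taylor}) follows from $\|x-o_\pm\|\ge r/2$ and
\[
\|y-o\|\le\|x-o\|+\frac{2\langle x-o,y-x\rangle+\|y-x\|^2}{2\|x-o\|}.
\]
Expanding $\delta(z)-\delta(y)$ both at $x$ and at $y$, for $\|z-y\|=\|x-y\|$, gives the Lipschitz property. Hence, on any ball of radius at most $cr$ which meets $\{|\delta|\le r/4\}$, the derivative of $\delta$ in some fixed direction is at least $1/2$. Fubini's theorem gives (\ref{slab}) for $u\le cr$. For larger $u$, cover $B(0,R+r)$ by a bounded number of such balls.
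\end{proof}

\section{Total curvatures as polynomials in the indicator function}\label{sec:poly}

Fix $1\le j\le d-1$. We discretize the Crofton formula in Theorem \ref{fed} by computing $\chi(S\cap E)$ on a lattice. Lattice versions of this formula are familiar in image analysis and physics, see, e.g., Schmalzing and Buchert \cite{sb}, and a three-point formula for the planar Euler characteristic is given by Lachi\`eze-Rey \cite{lr}. We need a version with a second-order error and bounded kernels, and we obtain it by randomizing the shape of the lattice.

Let $\mathcal T$ be the Freudenthal--Kuhn triangulation of $\R^j$. Its simplices are the chains $\sigma=\{v_0<\dots<v_k\}\subset\Z^j$, in the coordinatewise order, with $v_k-v_0\in\{0,1\}^j$. Let $\mathcal T_0$ consist of those with $v_0=0$. For finite $A\subset\Z^j$ put $\chi_{\mathcal T}(A)=\sum_{\sigma\subset A}(-1)^{|\sigma|-1}$.

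\begin{lemma}\label{flip}
Let $\theta>0$ and let $\ell$ be a linear function with $\max_{1\le i\le j}|\ell(e_i)|>2j\theta$. Assume that $A$ contains every neighbour $v$ of $0$ in $\mathcal T$ with $\ell(v)<-\theta$, and none with $\ell(v)>\theta$. Then $\chi_{\mathcal T}(A\cup\{0\})=\chi_{\mathcal T}(A\setminus\{0\})$.
\end{lemma}

\begin{proof}
Put $e_0=-e_1-\dots-e_j$. The neighbours of $0$ are the points $e_I=\sum_{i\in I}e_i$, where $I$ is a non-empty proper subset of $\{0,\ldots,j\}$. The simplices containing $0$ correspond to chains of such subsets. So the difference in question is $1-\chi(P)$, where $P$ is the order complex of $\{I:e_I\in A\}$.

As $\sum_{i=0}^j\ell(e_i)=0$, there are $a,b$ with $\ell(e_a)<-2\theta$ and $\ell(e_b)>2\theta$. By the assumption on $A$, the four order-preserving maps which send $I$ to
\[
I\ \supset\ I\setminus\{b\}\ \subset\ (I\setminus\{b\})\cup\{a\}\ \supset\ \{a\}
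\]
take $P$ into itself. Comparable order-preserving maps are homotopic (Quillen \cite[1.3]{quillen}). Hence $P$ is contractible and $\chi(P)=1$.
\end{proof}

Let $M$ be a $d\times j$ matrix whose columns are independent and uniform on $B(0,1)$. Put $|M|=\det(M^\top M)^{1/2}$ and $\kappa=(c_{d,j}\E|M|)^{-1}$. For small $\eps>0$ and bounded $\varphi$ with compact support, define
\begin{equation}\label{F}
F(\varphi)=\kappa\eps^{-j}\sum_{\sigma\in\mathcal T_0}(-1)^{|\sigma|-1}\,\E\int_{\R^d}\prod_{v\in\sigma}\varphi(x+\eps Mv)\,dx .
\end{equation}

\begin{proposition}\label{bias}
For all $S\in\mathcal S$, $|F(\one_S)-\Phi_{d-j}(S)|\le C\eps^2$.
\end{proposition}

\begin{proof}
For $y\in(M\R^j)^\perp$ and $w\in[0,\eps)^j$, put $g(u)=\delta(y+M(w+u))$. Let $\eps_k=2^{-k}\eps$ and $A_k=\{v\in\Z^j:g(\eps_kv)\ge0\}$. Write $\int\cdot\,dm$ for $\kappa\eps^{-j}\E[\,|M|\iint\cdot\,dy\,dw]$. The space $M\R^j$ is uniformly distributed and independent of $|M|$. A change of variables and Theorem \ref{fed} give
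\[
F(\one_S)=\int\chi_{\mathcal T}(A_0)\,dm,\qquad\Phi_{d-j}(S)=\int\chi(\{g\ge0\})\,dm .
\]
Call $x$ \emph{$k$-critical} if $|\delta(x)|\le C_1\eps_k^2$ and $\max_i|\langle\nu(x),Me_i\rangle|\le C_1\eps_k$, where $C_1$ is a large constant. Let $N_k$ count the $k$-critical points of the form $y+M(w+\eps_kv)$, $v\in\Z^j$. For fixed $x$ the second condition has probability at most $C\eps_k^j$. Hence, by (\ref{slab}),
\begin{equation}\label{crit}
\int N_k\,dm=\kappa\eps_k^{-j}\,\E\mu\{x:x\text{ is $k$-critical}\}\le C\eps_k^2 .
\end{equation}

Let $\bar g_k$ be the piecewise linear interpolant of $g$ on $\eps_k\mathcal T$. The set $\{\bar g_k\ge0\}$ deformation retracts onto the subcomplex spanned by the vertices it contains. This holds both for $\eps_k\mathcal T$ and for its refinement $\eps_{k+1}\mathcal T$. So $\chi_{\mathcal T}(A_k)=\chi_{\mathcal T}(A')$, where $A'=\{v:\bar g_k(\eps_{k+1}v)\ge0\}$.

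We have $|g-\bar g_k|\le C\eps_k$ everywhere and, by (\ref{taylor}), $|g-\bar g_k|\le C\eps_k^2$ where $|g|\le r/2$. If $v\in A'\Delta A_{k+1}$, the corresponding point $x\in\R^d$ therefore has $|\delta(x)|\le C\eps_k^2$. At each neighbour $v+e$, both $g$ and $\bar g_k$ equal $-\eps_{k+1}\langle\nu(x),Me\rangle+O(\eps_k^2)$. Pass from $A'$ to $A_{k+1}$ one point at a time. Each step changes $\chi_{\mathcal T}$ by a bounded amount, and by Lemma \ref{flip} it changes nothing unless $x$ is $(k+1)$-critical. Thus
\begin{equation}\label{dyadic}
|\chi_{\mathcal T}(A_k)-\chi_{\mathcal T}(A_{k+1})|\le CN_{k+1}.
\end{equation}

If $g$ and $\nabla g$ have a common zero, then $N_k\ge1$ for all $k$, and by (\ref{crit}) this happens on an $m$-null set. Otherwise, the flow of a smooth vector field close to $\nabla g$ defines a collar of the compact set $\{g=0\}$. On the collar $\bar g_k\to g$ and $\nabla\bar g_k\to\nabla g$ uniformly. So for large $k$ both functions change sign exactly once on each flow line of the collar, and they have the same sign elsewhere. Then $\chi_{\mathcal T}(A_k)=\chi(\{\bar g_k\ge0\})=\chi(\{g\ge0\})$. Summing (\ref{dyadic}) over $k$ and using (\ref{crit}) concludes the proof.
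\end{proof}

Given $\sigma=\{0<v_1<\dots<v_{k-1}\}\in\mathcal T_0$, choose one index in the support of each increment $v_l-v_{l-1}$. In (\ref{F}), replace the corresponding columns of $M$ by the new variables $x+\eps Mv_l$. This substitution has Jacobian $\eps^{(k-1)d}$. After integrating out the other columns and symmetrizing, we get
\begin{equation}\label{kernels}
F(\varphi)=\sum_{k=1}^{j+1}\int F_k\,\varphi^{\otimes k},
\end{equation}
with known, bounded, symmetric kernels $F_k$. We use (\ref{kernels}) to define $F$ also on finite signed measures, \emph{omitting the terms in which an atom is repeated}. For a function or measure $\varphi$ carried by $S$, the binomial theorem gives
\begin{equation}\label{expand}
F(\one_S+\varphi)=F(\one_S)+\sum_{m=1}^{j+1}\int_{S^m}g_m\,\varphi^{\otimes m},
\end{equation}
with symmetric kernels $g_m$ depending on $S$. Near $\partial S$ they are much smaller than their trivial bound.

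\begin{proposition}\label{kernel}
For almost all $(x_1,\ldots,x_m)\in S^m$, the kernel $g_m$ vanishes unless all $\|x_i-x_l\|\le j\eps$, and
\[
|g_m(x_1,\ldots,x_m)|\le C\eps^{-j-(m-1)d}\left(\frac{t+\eps^2}{\eps}\right)^{j+1-m},\qquad t=\max_i\delta(x_i).
\]
\end{proposition}

\begin{proof}
Let $A=\{v:x+\eps Mv\in S\}$. Expand the products in (\ref{F}), and translate so that the face carrying $\varphi$ belongs to $\mathcal T_0$. The term of degree $m$ becomes
\[
\kappa\eps^{-j}\sum_{\tau\in\mathcal T_0,\,|\tau|=m}\E\int\Delta_\tau\prod_{v\in\tau}\varphi(x+\eps Mv)\,dx,
\]
where
\[
\Delta_\tau=\sum_{\sigma\supset\tau}(-1)^{|\sigma|-1}\one\{\sigma\setminus\tau\subset A\}
=\sum_{U\subset\tau}(-1)^{|\tau\setminus U|}\chi_{\mathcal T}((A\setminus\tau)\cup U).
\]
Since $|\Delta_\tau|\le C$, the substitution above gives the support property and the bound $C\eps^{-j-(m-1)d}$. This suffices if $t>\eps$.

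Suppose that the points $x+\eps Mv$, $v\in\tau$, have depths in $[0,t]$, with $t\le\eps$. Put $\ell(v)=\eps\langle\nu(x),Mv\rangle$ and $\theta=t+C\eps^2$. By (\ref{taylor}), $|\ell|\le\theta$ on $\tau$, and every set $(A\setminus\tau)\cup U$ satisfies the assumption on $A$ in Lemma \ref{flip}. Pairing $U$ with $U\cup\{0\}$ shows that $\Delta_\tau=0$ unless $|\langle\nu(x),Me_i\rangle|\le2j\theta/\eps$ for all $i$. So each of the $j+1-m$ columns which are integrated out contributes a factor $C\theta/\eps$.
\end{proof}

\section{An estimator based on the $\alpha$-convex hull}\label{sec:upper}

By (\ref{kernels}), $F(\one_S)$ is the mean of a $U$-statistic of order $j+1$. We reduce its variance by conditioning on the hull of the sample. This device is due to Baldin and Rei\ss\ \cite{baldin} for the volume of a convex body. Last and Molchanov \cite{lm} develop it for general hulls and statistics of higher order. Put
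\begin{equation}\label{scales}
h=n^{-1/(d+1)},\qquad s=h^{(d-1)/(j(d+2)+4)},\qquad\eps=sh,
\end{equation}
so that $\eps^2=n^{-\rho_j}$. The faces of the hull have width of order $h$, so the lattice is finer than the hull. Put also $\alpha=r/2$, $\beta=n^{-1/(d+8)}$ and $\lambda=n/6$.

Split the sample into three parts of size $\lfloor n/3\rfloor$, and call the first one $\mathcal X$. Draw an independent Poisson variable $N$ with mean $\lambda$, and let $\eta$ consist of the first $N$ points of the third part. Except on an event of probability at most $e^{-cn}$, $\eta$ coincides with a Poisson process of intensity $\lambda f$ on $S$.

A closed ball of radius $\alpha$ is called \emph{empty} if its interior misses $\mathcal X\cup\eta$. Let $Z=Z(\eta)$ be the union of the empty balls. Its complement $H=H(\eta)$ is the interior of the $\alpha$-convex hull of $\mathcal X\cup\eta$, and $H\subset S$ by the outside rolling condition. The points of $\xi=\eta\cap Z$ are called \emph{extreme}. We identify finite sets with their counting measures.

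The second part of the sample serves to estimate $f$. Given $x$, choose measurably a ball $B$ of radius $\beta$ inside $H(\emptyset)\cap B(x,5\beta)$. Let $q$ be the polynomial of degree at most $3$ such that $\int_BqP=P(x)$ for all polynomials $P$ of degree at most $3$. Let $\hat f(x)$ be the average of $q\one_B$ over the second part, truncated to $[1/Q,Q]$. If there is no such ball, put $\hat f(x)=1$. Our estimator is
\begin{equation}\label{est}
\hat\Phi_{d-j}=F\bigl(\one_H+(\lambda\hat f)^{-1}\xi\bigr),
\end{equation}
truncated to a fixed bounded interval containing $\Phi_{d-j}(\mathcal S)$.

\begin{theorem}\label{upper}
For $1\le j\le d-1$,
\[
\sup_{(S,f)\in\mathcal P}\E|\hat\Phi_{d-j}-\Phi_{d-j}(S)|\le Cn^{-\rho_j}.
\]
\end{theorem}

\begin{proof}
A covering argument gives $\PP(d_H(\mathcal X,S)>\beta)\le C\beta^{-d}e^{-cn\beta^d}$. As the estimator is bounded, we may condition on $\mathcal X$, assume that $d_H(\mathcal X,S)\le\beta\le\alpha/9$, and treat $\eta$ as a Poisson process. It then suffices to study (\ref{est}) without truncation.

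Consider an empty ball $B(o,\alpha)$ which meets $S$. Its centre is at distance at least $\alpha-\beta$ from $S$. So $o=p+(\alpha-t)\nu(p)$, with a \emph{base point} $p\in\partial S$ and a \emph{penetration} $t\in[0,\beta]$. Its points have depth at most $t$. In particular $H(\emptyset)\supset\{\delta>\beta\}$, and the ball used for $\hat f(x)$ exists for all $x\in S$. Since $|q|\le C\beta^{-d}$ on that ball,
\begin{equation}\label{dens}
\E|\hat f(x)-f(x)|\le C\beta^4+C(n\beta^d)^{-1/2}\le Cn^{-4/(d+8)}\le Cs^{2j+2}.
\end{equation}
The last step uses $\frac{2j+2}{j(d+2)+4}\le\frac4{d+6}$ and $(d-1)(d+8)\le(d+1)(d+6)$. The rest of the proof relies on three lemmas.

\begin{lemma}\label{balls}
Let $B=B(p+(\alpha-t)\nu(p),\alpha)$, with $p\in\partial S$ and $0\le t\le\beta$.

(a) If $y\in B\cap S$, then $\|y-p\|^2\le4\alpha t$.

(b) If $t>0$, $y\in S$, $\|y-p\|^2\le\alpha t/4$ and $\delta(y)\le t/2$, then $y\in\mathrm{int}(B)$.

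(c) If $x\in B\cap S$ and $y\notin\mathrm{int}(B)$, then $\delta(x)-\delta(y)\le C\|x-y\|(\sqrt t+\|x-y\|)$.
\end{lemma}

\begin{proof}
Let $o$ be the centre and $b=\alpha-t$, so that $\|y-o\|^2=b^2+\|y-p\|^2-2b\langle y-p,\nu(p)\rangle$. For $y\in S$ the outside ball gives $2r\langle y-p,\nu(p)\rangle\le\|y-p\|^2$. Hence $\|y-o\|^2\ge b^2+\|y-p\|^2/2$, which proves (a). By (\ref{taylor}), $\|y-o\|^2\le b^2+2b\delta(y)+2\|y-p\|^2$, which proves (b). In (c), the inequality $\|y-o\|\ge\|x-o\|$ reads
\[
2b\langle y-x,\nu(p)\rangle\le\|y-x\|^2+2\langle y-x,x-p\rangle .
\]
Now use (\ref{taylor}) at $x$, together with $\|x-p\|+\|\nu(x)-\nu(p)\|\le C\sqrt t$.
\end{proof}

\begin{lemma}\label{markov}
We have $Z(\eta)=Z(\xi)$. Given $\xi$, the set $\eta\setminus\xi$ is a Poisson process of intensity $\lambda f$ on $H$.
\end{lemma}

\begin{proof}
Suppose that $B_0=B(o,\alpha)$ is empty for $\xi$ but not for $\eta$. Let $B_u=B_0+u\nu(p)$, $0<u\le t$. By Lemma \ref{balls} (a), a point $y\in S\cap B_u$ satisfies $\langle y-o,\nu(p)\rangle\le2\sqrt{\alpha t}-(\alpha-t)<0$. Hence $S\cap B_u\subset\mathrm{int}(B_0)$. Take the least $u$ for which $\mathrm{int}(B_u)$ misses $\eta$. Then $B_u$ is empty for $\eta$ and has a point of $\eta$ on its boundary. This point belongs to $\xi\cap\mathrm{int}(B_0)$, a contradiction. So $Z(\eta)=Z(\xi)$.

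Adding points in $H(\xi)$ destroys no empty ball. Thus a partition $\eta=\xi'\cup\zeta$ has $\xi'=\xi$ if and only if $\xi'\subset Z(\xi')$ and $\zeta\subset H(\xi')$. The density of a Poisson configuration is a product over its points, and the second claim follows.
\end{proof}

For $z\in S$, let $L(z)$ be the least positive integer such that every empty ball meeting $S$ satisfies $t\le h^2L(z)+h\|p-z\|$. It is a decreasing functional of $\eta$. By Lemma \ref{balls} (a), every empty ball containing a point $x\in S$ satisfies $t\le h^2L(z)+h\|x-z\|+2h\sqrt{\alpha t}$, and hence
\begin{equation}\label{local}
t\le C\bigl(h^2L(z)+h\|x-z\|\bigr).
\end{equation}

\begin{lemma}\label{tail}
$\PP(L(z)\ge\ell)\le Ce^{-c\ell}$ and $\PP(z\in Z)\le Ce^{-c\delta(z)/h^2}$.
\end{lemma}

\begin{proof}
If $L(z)>\ell\ge1$, some empty ball has $u<t\le2u$ and $\|p-z\|\le2u/h$, where $u=2^k\ell h^2\le\beta$ for some $k\ge0$. Take a $(\sqrt{\alpha u}/4)$-net of $\partial S\cap B(z,2u/h)$ with at most $C(u/h^2)^{d/2}$ points. By Lemma \ref{balls} (b), for some point $p'$ of the net, $\eta$ misses
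\[
\{y\in S:\|y-p'\|\le\sqrt{\alpha u}/4,\ \delta(y)\le u/2\}.
\]
By (\ref{taylor}) this set has volume at least $cu^{(d+1)/2}$. So
\[
\PP(L(z)>\ell)\le C\sum_{k\ge0}(2^k\ell)^{d/2}\exp\bigl(-c(2^k\ell)^{(d+1)/2}\bigr)\le Ce^{-c\ell}.
\]
The second bound follows from (\ref{local}) with $x=z$.
\end{proof}

\noindent\emph{The mean.} Let $\Phi^*$ be given by (\ref{est}) with $f$ in place of $\hat f$. By Lemma \ref{markov} and Mecke's formula, $\Phi^*=\E[F((\lambda f)^{-1}\eta)\mid\xi]$, and so $\E\Phi^*=F(\one_S)$. By Proposition \ref{bias} its bias is $O(\eps^2)$.

Apply (\ref{expand}) with $\varphi=(\lambda f)^{-1}\xi-\one_{S\cap Z}$. Then $\Phi^*-F(\one_S)$ is a fixed linear combination of the variables
\[
W_{m,k}=\sum_{x_1,\ldots,x_k}\ \prod_{i\le k}\frac1{\lambda f(x_i)}\int_{S^{m-k}}g_m(x_1,\ldots,x_m)\prod_{i\le m}\one_Z(x_i)\,dx_{k+1}\cdots dx_m ,
\]
where $1\le m\le j+1$, $0\le k\le m$, and the sum is over distinct points of $\eta$. Since $\eps\le h$, Proposition \ref{kernel} gives
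\begin{equation}\label{gamma}
|g_m|\le C\gamma_m\bigl(1+\max_i\delta(x_i)/h^2\bigr)^j,\qquad\gamma_m=s^{-2j}(\eps^{d-1}h^2)^{-(m-1)}.
\end{equation}

\medskip
\noindent\emph{The effect of $\hat f$.} Let $\overline W_{m,k}$ be defined as $W_{m,k}$, with $|g_m|$ in place of $g_m$. The set $Z$ decreases when points are added. So Mecke's formula, Lemma \ref{tail} and (\ref{slab}) give
\[
\E\overline W_{m,k}\le\int_{S^m}|g_m|\,\PP(x_1,\ldots,x_m\in Z)\le C\gamma_mh^2(\eps^{d-1}h^2)^{m-1}=Ch^2s^{-2j}.
\]
As $\hat f$ is independent of $\eta$, (\ref{dens}) shows that replacing $f$ by $\hat f$ causes a mean error of at most $Ch^2s^2=C\eps^2$.

\medskip
\noindent\emph{The variance.} Let $D_z$ be the change in $W_{m,k}$ when a point $z\in S$ is added to $\eta$, and put $L=L(z)$. If $z\notin Z$, then $D_z=0$. Assume $z\in Z$, so that $\delta(z)\le Ch^2L$.

A point of $S$ which leaves $Z$ lies in an empty ball containing $z$. By (\ref{local}) and Lemma \ref{balls} (a) it is within $ChL$ of $z$. An $m$-tuple whose contribution changes contains either such a point or $z$. It has diameter at most $j\eps$, and all its points belong to $Z(\eta)$. By (\ref{local}), the empty balls containing these points have penetration at most $Ch^2L$. So the tuple lies in $R_L$, where
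\[
R_\ell=\{x\in S:\|x-z\|\le Ch\ell,\ \delta(x)\le\min(Ch^2\ell,\beta)\},\qquad\lambda\mu(R_\ell)\le C\ell^d .
\]
Moreover, $x_1,\ldots,x_k$ are extreme points of one configuration, either $\eta$ or $\eta\cup\{z\}$. By Lemma \ref{balls} (c) they satisfy, with $\ell=L$,
\begin{equation}\label{tight}
\|x_i-x_l\|\le j\eps,\qquad|\delta(x_i)-\delta(x_l)|\le C\eps h\ell\qquad(i,l\le k).
\end{equation}

For $k\ge1$, let $N_\ell$ count the $k$-tuples of distinct points of $(\eta\cup\{z\})\cap R_\ell$ which satisfy (\ref{tight}). Integrating (\ref{gamma}) over the other $m-k$ variables, we get
\[
|D_z|\le C\lambda^{-k}\gamma_kL^{2j}N_L\le C\lambda^{-1}s^{-2j-(k-1)(d-1)}L^{2j}N_L .
\]
Expand $\E N_\ell^2$ by Mecke's formula. In the first tuple fix one point, taking $z$ if it occurs. By (\ref{slab}) and (\ref{tight}), each of the other $k-1$ points contributes a factor $C\lambda\eps^dh\ell\le Cs^d\ell$. Every remaining point contributes at most $C\ell^d$. So $\E N_\ell^2\le C\ell^Cs^{(k-1)d}$.

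Now $N_\ell$ is increasing and $L$ is decreasing. Harris' inequality and Lemma \ref{tail} give
\[
\E D_z^2\le C\lambda^{-2}s^{-4j-(k-1)(d-2)}\sum_{\ell\ge c\delta(z)/h^2}\ell^C\,\PP(L\ge\ell)
\le C\lambda^{-2}s^{-j(d+2)}e^{-c\delta(z)/h^2},
\]
because $k-1\le j$. For $k=0$ we have $|D_z|\le C\gamma_1L^{2j}\mu(R_L)$, which gives the same final bound. Also $D_z=0$ if $\delta(z)>\beta$. By Poincar\'e's inequality, (\ref{slab}) and (\ref{scales}),
\[
\Var W_{m,k}\le C\lambda^{-1}h^2s^{-j(d+2)}\le Ch^4s^4=C\eps^4 .
\]
Thus the bias, the effect of $\hat f$ and the standard deviation are all $O(\eps^2)$. This concludes the proof of Theorem \ref{upper}.
\end{proof}

\section{Optimality: random convex bodies with the same $j$-point probabilities}\label{sec:lower}

We use the method of two fuzzy hypotheses (Tsybakov \cite[Section 2.7.4]{tsybakov}), with the usual local perturbations of a ball, as in \cite{apr}. Priors with matching moments go back to Lepski et al.\ \cite{lns}. Here the entire joint law of the boundary at any $j$ locations has to be matched. The tool is Cayley's operator $\Omega=\det(\partial/\partial T_{kl})_{0\le k,l\le j}$, which acts on functions of a $(j+1)\times(j+1)$ matrix $T$.

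\begin{theorem}\label{lower}
Let $1\le j\le d-1$, and let $\mathcal S_0$ be the class of convex sets in $\mathcal S$ with $C^\infty$ boundary. For uniform samples of size $n$,
\[
\inf_{\hat\Phi}\ \sup_{S\in\mathcal S_0}\E|\hat\Phi-\Phi_{d-j}(S)|\ge cn^{-\rho_j}.
\]
Consequently, the minimax risks over $\mathcal S_0$ and over $\mathcal P$ are both of exact order $n^{-\rho_j}$.
\end{theorem}

\begin{proof}
Keep $h$ as in (\ref{scales}). Multiply $s$ by a small constant $c_0$, round it down so that $1/s$ is an integer, and put $\eps=sh$.

Fix $r_0\in(r,R)$. Near its north pole, $\partial B(0,r_0)$ is the graph of $G_0(x)=(r_0^2-\|x\|^2)^{1/2}$, $x\in\R^{d-1}$. In $\{\|x\|\le r_0/2\}$ place $N\asymp h^{-(d-1)}$ disjoint \emph{cells} of the form $x_0+h[-2,2]^{d-1}$. Over each cell replace $G_0$ by
\[
G_0(x)+\theta h^2g((x-x_0)/h),
\]
with independent copies of the random function $g$ defined below. This function is smooth, is supported in $(-2,2)^{d-1}$, and has $C^2$ norm bounded uniformly in $s$. For a small constant $\theta>0$, the resulting set $S$ has principal curvatures in $(0,1/r)$. By Blaschke's rolling theorem (see \cite{walther}), $S\in\mathcal S_0$.

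Choose $\phi\in C_c^\infty((0,1)^{d-1})$ orthogonal to all polynomials of degree at most $2$ and with $\int\phi^{j+1}>0$. For example, add five equally spaced, disjointly supported translates of a non-negative bump, with coefficients $1,-4,6,-4,1$. Write $\tilde x=(1,x^{(1)},\ldots,x^{(j)})^\top$, where the $x^{(l)}$ are the first $j$ coordinates of $x$, and put
\[
\psi_T(x)=\phi(x)\,\tilde x^\top T\tilde x .
\]
Note that $\int\psi_T=0$. Take a smooth non-zero $\omega\ge0$, compactly supported in the open unit cube of matrices, with $|\Omega\omega|\le1$. Then $\pi_\pm=1\pm\Omega\omega$ are probability densities on that cube.

Divide $[0,1]^{d-1}$ into \emph{subcells} $z_b+[0,s]^{d-1}$. Let $\zeta\ge0$ be smooth, supported in $(-2,2)^{d-1}$, and equal to $1$ on $[0,1]^{d-1}$. Under the prior with sign $\pm$, put
\[
g(x)=\zeta(x)\langle a,\tilde x\rangle+s^2\sum_b\psi_{T_b}((x-z_b)/s),
\]
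where $a$ is uniform on $[0,1]^{j+1}$, the $T_b$ have density $\pi_\pm$, and all are independent. We have $|g|\le g^*:=C\zeta$. Finally, with probability $1/2$ replace $g$ by $g^*$.

Suppose that we observe a Poisson process on $S$ with intensity $2n/(b_dr^d)$. Over one cell use the coordinates $(x,y)\mapsto(x_0+hx,\,G_0(x_0+hx)+\theta h^2y)$. Only the points in $\{|y|\le g^*(x)\}$ carry information on $g$, and they have a constant intensity $\lambda_0$ below the graph of $g$. With respect to their law $\PP^*$ for $g=g^*$, their densities under the two priors are
\[
p_\pm=\E_\pm\Bigl[e^{\lambda_0\int(g^*-g)}\prod_i\one\{y_i\le g(x_i)\}\Bigr]\ge\frac12 .
\]
The exponential factor is bounded and does not depend on the $T_b$. The proof rests on two lemmas.

\begin{lemma}\label{chi}
$\E^*(p_+-p_-)^2\le Cs^{j(d+2)+4}$.
\end{lemma}

\begin{proof}
Fix the points $(x_i,y_i)$. Replace each indicator by $\Theta(g(x_i)-y_i)$, where $\Theta$ is smooth and non-decreasing, equal to $0$ on $(-\infty,-\tau]$ and to $1$ on $[0,\infty)$, with $0<\tau\le s$. Change the laws of the $T_b$ from $\pi_-$ to $\pi_+$ one at a time. After integration by parts, the effect of one change is bounded by
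\[
C\,\E\int\omega(T_b)\Bigl|\Omega\prod_i\Theta(g(x_i)-y_i)\Bigr|\,dT_b .
\]

For the points over the $b$-th subcell put $u_i=(x_i-z_b)/s$. Let $\partial_i$ differentiate the $i$-th factor of the product. The matrix of operators $(\partial/\partial T_{kl})$ acts as $s^2\sum_i\phi(u_i)\tilde u_i\tilde u_i^\top\partial_i$. By the Cauchy--Binet formula,
\begin{equation}\label{binet}
\Omega=s^{2j+2}\sum_{|I|=j+1}D_I^2\prod_{i\in I}\phi(u_i)\partial_i,\qquad D_I=\det(\tilde u_i)_{i\in I}.
\end{equation}
The term with index $I$ is at most $Cs^{2j+2}D_I^2\prod_{i\in I}\Theta'(g(x_i)-y_i)$ in absolute value. The map $a\mapsto(g(x_i))_{i\in I}$ is affine with determinant $s^jD_I$, and $\int\Theta'=1$. So the mean of this term over $a$ is at most $Cs^{j+2}|D_I|\le Cs^{j+2}$. As $g$ is $C$-Lipschitz, the term vanishes unless $\{(x_i,y_i):i\in I\}$ has diameter at most $Cs$.

Let $J$ count the subsets of $j+1$ points with diameter at most $Cs$. Summing over $b$ and letting $\tau\to0$, we obtain $|p_+-p_-|\le Cs^{j+2}J$. By Mecke's formula $\E^*J^2\le Cs^{jd}$, which proves the lemma.
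\end{proof}

\begin{lemma}\label{sep}
$|\E_+\Phi_{d-j}(S)-\E_-\Phi_{d-j}(S)|\ge c\eps^2$ and $\Var_\pm\Phi_{d-j}(S)\le Ch^{d+3}=o(\eps^4)$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ denote the $j$-th elementary symmetric function of the eigenvalues of a matrix. The first variation of $\Phi_{d-j}$ is a positive constant times the boundary integral of the normal velocity multiplied by $\sigma_j$ of the shape operator (Reilly \cite{reilly}). So, when a graph $G$ is changed to $G+w$, with $w$ compactly supported, $\Phi_{d-j}$ changes by
\begin{equation}\label{variation}
c\int_0^1\!\!\int w\,\sigma_j\bigl(-B(\nabla G+\tau\nabla w)(D^2G+\tau D^2w)\bigr)\,dx\,d\tau ,
\end{equation}
where $B(v)$ is the positive definite Hessian of $(1+\|v\|^2)^{1/2}$. Hence the cells make independent contributions of size $O(h^{d+1})$. This gives the variance bound.

Now fix everything except one matrix $T=T_b$, in a cell where $g$ has not been replaced by $g^*$. Let $G$ be the boundary without this bump. On the subcell, $G$ equals $G_0$ plus an affine function with slope $O(h)$. The bump is $w(x)=\theta\eps^2\psi_T((x-\bar x)/\eps)$, where $\bar x$ is a corner of the subcell. Freezing $\nabla G$ and $D^2G$ at $\bar x$, we find that (\ref{variation}) equals $\eps^{d+1}(P(T)+O(\eps))$. Here $P$ is a polynomial of degree at most $j+1$. Its part of degree $j+1$ is a fixed non-zero multiple of
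\[
\int\psi_T\,\sigma_j(B_0D^2\psi_T)\,dx,\qquad B_0=B(\nabla G(\bar x)).
\]
Since $\int P(\pi_+-\pi_-)=2(-1)^{j+1}\Omega P\int\omega$, we have to compute the constant $\Omega P$.

Fix $x$, and write $\widetilde{x+z}=U\tilde z$, where $\det U=1$. The operator $\Omega$ is unchanged in the variables $T'=U^\top TU$. Let $T''$ be $T'$ without row and column $0$. Then $\psi_T(x)=\phi(x)T'_{00}$. The matrix $D^2\psi_T(x)$ is $\phi(x)(T''+T''^\top)$, padded with zeros, plus terms linear in row $0$ and column $0$ of $T'$.

On a form of degree $j+1$, $\Omega$ returns the signed sum of the coefficients of the monomials $\prod_kT'_{k\pi(k)}$, over all permutations $\pi$. Our form is divisible by $T'_{00}$, so the terms from row and column $0$ in $D^2\psi_T$ contribute nothing. Therefore
\[
\Omega\bigl[\psi_T\,\sigma_j(B_0D^2\psi_T)\bigr](x)=\phi(x)^{j+1}\det(B_0')\;\Omega''\det(T''+T''^\top),
\]
where $B_0'$ is the leading $j\times j$ block of $B_0$ and $\Omega''$ is Cayley's operator in $T''$. The last factor is a positive constant. Indeed, the monomial of $\pi$ arises from the term $\pi'$ of the determinant only if $\pi$ is obtained by reversing cycles of $\pi'$, and then their signs agree. Also $\det B_0'\ge c$.

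Thus changing the law of one $T_b$ moves the mean of $\Phi_{d-j}(S)$ by at least $c\eps^{d+1}$, always in the same direction. There are at least $c\eps^{-(d-1)}$ subcells, and the lemma follows.
\end{proof}

By Lemma \ref{chi} and $p_-\ge1/2$, the $\chi^2$ divergence between the two laws of the whole process is at most $(1+Cs^{j(d+2)+4})^N-1$. For small $c_0$ their total variation distance is therefore at most $1/4$. So the two error probabilities of any test between them add up to at least $3/4$.

The process has at least $n$ points with probability at least $1-e^{-cn}$, and $n$ of them chosen at random form a uniform sample on $S$. Suppose that an estimator has maximal risk less than a small enough multiple of $\eps^2$. Compare it with the midpoint of the two means in Lemma \ref{sep}. By the inequalities of Markov and Chebyshev, the error probabilities of this test add up to less than $1/2$. This contradiction proves the lower bound, and Theorem \ref{upper} gives the last assertion.
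\end{proof}

\begin{remark}\rm
With at most $j$ points the sum in (\ref{binet}) is empty. So the two random convex bodies above have exactly the same probabilities $\PP(x_1,\ldots,x_j\in S)$, but different means of $\Phi_{d-j}$. By Proposition \ref{bias}, the probabilities for $j+1$ points do determine this mean. Hence the degree $j+1$ in (\ref{F}) cannot be lowered.
\end{remark}

\section{Applications}

\subsection{Estimation of the parallel volume}\label{sub:vol}

The function $t\mapsto\mu(B(S,t))$ is the basic object in \cite{cp} and \cite{ccm}. Its minimax rate is set by the slowest of its coefficients.

\begin{proposition}
Let $\Psi=\sum_{k=0}^da_k\Phi_{d-k}$, and assume that $j$ is the largest index in $\{1,\ldots,d-1\}$ with $a_j\ne0$. The minimax risk for $\Psi(S)$ over $\mathcal P$ is of exact order $n^{-\rho_j}$. In particular, for fixed $0<t<r$, the minimax risk for $\mu(B(S,t))$ is of exact order $n^{-2(d+1)/(d^2+d+2)}$.
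\end{proposition}

\begin{proof}
It suffices to estimate every other term with risk $o(n^{-\rho_j})$. For $1\le k<j$ use Theorem \ref{upper}. For the volume, the same proof with $F(\varphi)=\int\varphi$, so that $m=1$ and $g_1=1$, gives the risk $O(h^{(d+3)/2}+h^2n^{-4/(d+8)})=o(n^{-\rho_1})$. Finally, $\Phi_0$ is integer valued and, by Theorem \ref{fed}, uniformly continuous. So it is determined by $\mathcal X$ whenever $d_H(\mathcal X,S)\le\beta$.
\end{proof}

\subsection{Plug-in estimation for arbitrary convex bodies}\label{sub:conv}

Theorem \ref{upper} and \cite{bhh} show that, for convex bodies with a rolling ball, the plug-in estimators lose a power of $n$. We now drop the rolling condition. Let $K$ range over all convex bodies in $B(0,1)$, and let $K_n$ be the convex hull of a uniform sample on $K$. Denote by $\mathcal R_n$ the minimax risk for $\Phi_i(K)$, and by $\mathcal R_n^0$ the maximal risk of $\Phi_i(K_n)$. For $i=d$ it is known that $\mathcal R_n/\mathcal R_n^0\to0$; see \cite{brunel}. The remaining cases are as follows. The improved estimator extrapolates in the sample size, in the spirit of Good and Toulmin \cite{gt}.

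\begin{theorem}\label{convex}
(a) If $i=1$, then $\mathcal R_n$ and $\mathcal R_n^0$ are both of exact order $n^{-1/d}$.

(b) If $2\le i\le d-1$, then $\mathcal R_n/\mathcal R_n^0\to0$.
\end{theorem}

\begin{proof}
We use two bounds which hold uniformly over convex bodies of bounded volume in $\R^k$ (B\'ar\'any and Larman \cite{bl}; see also \cite[Section 2.1]{brunel}). The union of the caps of volume at most $v$ has volume $O(v^{2/(k+1)})$. The same bound holds for the mean volume missed by the hull of a Poisson process of intensity $1/v$ on the body.

Put $j=d-i$ and $a=2/(i+1+2j)$. Let $\Pi_\lambda$ be the hull of a Poisson($\lambda$) number of observations, and let $D(\lambda)=\Phi_i(K)-\E\Phi_i(\Pi_\lambda)$. By Kubota's formula, $\Phi_i$ is a multiple of the mean volume of the $i$-dimensional projections. So it suffices to bound means and variances for one projection $K'$ of $K$. After an affine map which does not decrease volumes, we may assume $B(0,1)\subset K'\subset B(0,i)$. The projected observations have a density $f$ with $f^{1/j}$ concave on $K'$, by the Brunn--Minkowski inequality. Hence $f(0)\ge c$, and $f\ge ct^j$ on $(1-t)K'$. The mean missed volume is then at most $Ct+C(\lambda t^j)^{-2/(i+1)}$. Taking $t=\min(1,\lambda^{-a})$ gives
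\begin{equation}\label{D}
D(\lambda)\le C\lambda^{-a}\quad(\lambda>0),\qquad\text{and so}\qquad\mathcal R_n^0\le Cn^{-a}.
\end{equation}

Consider $K=\{(x,y)\in\R^i\times\R^j:\|x\|+\|y\|\le1\}$. Its caps of height $t$ with normal close to $\R^i$ have volume $O(t^{(i+1)/2+j})=O(t^{1/a})$. So, in every projection onto a subspace close to $\R^i$, each point within $cn^{-a}$ of the boundary is missed with probability at least $1/2$. Thus $\mathcal R_n^0\ge cn^{-a}$.

\medskip
(a) Here $a=1/d$. Removing the cap $\{x>1-cn^{-1/d}\}$ from this body changes $\Phi_1$ by at least a multiple of $n^{-1/d}$. It changes the law of the sample by at most $1/2$ in total variation. Hence $\mathcal R_n\ge cn^{-1/d}$.

\medskip
(b) We show that $\mathcal R_n=o(n^{-a})$. Let $P$ be the projection of $\Pi_\lambda$. If $x\notin P\ne\emptyset$, then almost surely the point of $P$ nearest to $x$ lies in the relative interior of a unique face, with $k\le i$ vertices. A set of $k$ sample points spans this face exactly when two conditions hold. The foot of $x$ on their affine hull must lie inside their simplex, and the open half-space which contains $x$ and is bounded by the perpendicular hyperplane through the foot must contain no sample point. By Mecke's formula,
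\[
D(\lambda)=\sum_{k=0}^i\lambda^k\int_{[0,1]}e^{-\lambda u}\,m_k(du),
\]
with finite positive measures $m_k$. Hence $D$ extends analytically, and by (\ref{D})
\begin{equation}\label{analytic}
|D(z)|\le C(|z|/\mathrm{Re}\,z)^i(\mathrm{Re}\,z)^{-a},\qquad\mathrm{Re}\,z>0 .
\end{equation}
The same holds for each single projection.

Next we bound the variance. Let $\Delta_z$ be the volume lost by $P$ when the sample point $z$ is deleted. Poincar\'e's inequality and Mecke's formula give $\Var\mathrm{vol}(P)\le\E\sum_z\Delta_z^2$. Also $\E\sum_z\Delta_z=\lambda\frac{d}{d\lambda}\E\,\mathrm{vol}(P)\le C\lambda^{-a}$, by (\ref{analytic}) and Cauchy's estimate.

With probability $1-O(\lambda^{-4})$, every half-space of probability at least $C\log\lambda/\lambda$ contains two sample points. This is the $\eps$-net theorem of Haussler and Welzl \cite{hw}, applied to two halves of the process. A point $x$ lost by deleting $z$ lies in a half-space $\Gamma$ whose only sample point is $z$. If $x\in(1-2t)K'$, shrinking $\Gamma\cap K'$ by one half towards $x$ takes it into $\Gamma\cap(1-t)K'$. So on the above event $\mathrm{vol}(\Gamma\cap K')\le v:=C\log\lambda/(\lambda t^j)$.

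Slice $K'$ by parallel hyperplanes, and suppose that the one through $x$ is at distance $u$ from $z$. The cone with apex $z$ over the slice of $\Gamma\cap K'$ has volume at most $v$. So $x$ lies in a cap of the slice of $K'$ with $(i-1)$-volume at most $iv/u$. Such points fill an $(i-1)$-volume of at most $C\min(1,(v/u)^{2/i})$. Integrating over the slices gives $\Delta_z\le Ct+Cv^{2/i}\log\lambda$. With $t=\lambda^{-2/(i+2j)}$ this is $o(\lambda^{-a})$. The exceptional event contributes $O(1/\lambda)$ to $\E\sum_z\Delta_z^2$, and $2a<1$. Therefore, uniformly in $K$,
\begin{equation}\label{var}
\Var\Phi_i(\Pi_\lambda)=o(\lambda^{-2a}).
\end{equation}

Finally, take $\lambda=n/2$ and $\gamma>0$. By (\ref{analytic}), the functions $\varphi(z)=\lambda^aD(\lambda z)$ are bounded on compact subsets of the right half-plane, uniformly in $K$ and $n$. There is also a fixed $z_0>0$ with $|\varphi(z_0)|\le\gamma$ for all of them. Expand $\varphi$ in powers of $(z-1)/(z+1)$. A fixed partial sum approximates $\varphi(z_0)$ within $\gamma$. Its coefficients are uniformly approximated by finite differences of $\varphi$ at points of $(0,1]$. Both steps are exact for constant functions. We obtain finitely many $p_k\in(0,1]$ and weights $w_k$, independent of $K$ and $n$, with
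\[
\sum_kw_k=1,\qquad\Bigl|\sum_kw_k\varphi(p_k)\Bigr|\le3\gamma .
\]
The bounded estimator $\sum_kw_k\Phi_i(\Pi_{p_k\lambda})$ needs at most $n$ observations, except with exponentially small probability. By (\ref{var}) its maximal risk is at most $(3\gamma+o(1))\lambda^{-a}$. As $\gamma$ is arbitrary, (b) follows.
\end{proof}

\begin{remark}\rm
Part (a) shows that the inside rolling condition cannot be dropped from Theorem \ref{upper}. For $2\le i\le d-1$, the exact order of the minimax risk over all convex bodies is not determined here.
\end{remark}

\end{document}
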